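\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nonvanishing of Dirichlet $L$-functions on the real axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at least $49.5\%$ of the primitive Dirichlet $L$-functions to a large prime modulus have no zero anywhere on the segment $0<s\le 1$. We also give explicit, exponentially decaying bounds for the proportion that vanish to a given order at $s=1/2$.
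\end{abstract}

\maketitle

%==================================
\section{Introduction}
%==================================

A Dirichlet $L$-function is not expected to vanish anywhere on the segment $0<s\le 1$. This expectation combines two conjectures. The generalized Riemann hypothesis (GRH) rules out every point of the segment except $s=\half$, and a conjecture usually attributed to Chowla rules out that point as well. Both are open, and so one looks for results that hold for many members of a family. Nearly all such results concern the central point alone. A notable exception is the theorem of Conrey and Soundararajan \cite{consou} that at least $20\%$ of the quadratic $L$-functions $L(s,\chi_{-8d})$ have no zero on the segment.

The subject of this paper is the family
\begin{align*}
\{L(s,\chi):\chi \text{ primitive modulo } p\},
\end{align*}
where $p$ is a large prime. Under GRH, Murty \cite{murty} showed that a proportion $\half-o(1)$ of its members are nonzero at the central point, and hence on the whole segment. Our aim is to come as close to this as possible without any hypothesis.

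Unconditional work on the central value begins with Balasubramanian and Murty \cite{balmur}, who obtained a small positive proportion. Iwaniec and Sarnak \cite{iwasar} multiplied $L(\half,\chi)$ by the mollifier
\begin{align*}
M(\chi)=\sum_{m\le p^\theta}\frac{\mu(m)\chi(m)}{m^\half}\Big(1-\frac{\log m}{\log p^\theta}\Big)
\end{align*}
and compared the first two moments of the product. This gives the proportion $\frac{\theta}{1+\theta}$ for $\theta<\half$, that is, $\frac13-\epsilon$. Bui \cite{bui} reached $0.3411$ with a mollifier of a different shape.

Michel and VanderKam \cite{micvan} added to $M(\chi)$ a second piece involving the root number. By the functional equation, this amounts to working with the real part of $L(\half,\chi)M(\chi)$. The proportion becomes $\frac{2\theta}{1+2\theta}$, but one must now also average
\begin{align}\label{cross}
L(\thalf,\chi)^2M(\chi)^2,
\end{align}
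which they could do for $\theta<\frac14$. Khan and Ngo \cite{khango} extended the range to $\theta<\frac3{10}$ and so obtained $\frac38-\epsilon$. Khan, Mili\'cevi\'c and Ngo \cite{kmn} improved this to $\frac5{13}-\epsilon\approx 0.3846$, using pieces of unequal length. This is the best proportion in the literature for prime moduli. For general moduli, see Qin and Wu \cite{qinwu} and Durkan and Pearce-Crump \cite{durpea}. None of these results excludes real zeros other than $\half$.

Two ideas allow us to treat the whole segment. The first is a bound for bilinear forms in the Kloosterman sums $S(n,\overline m;p)$ which saves a power of $p$ over Plancherel's inequality whenever $m,n\le p^{1-\eta}$ (Lemma \ref{bilinear}). It lets us average \eqref{cross}, with shifts, for every $\theta<\half$. In the spirit of Sarnak and Xue \cite{sarxue}, we show that one large eigenvalue of a certain operator would produce many, and that this is incompatible with a bound for the trace of a high power. The trace is estimated by means of Deligne's theory of weights.

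The second idea is a way to detect a real zero whose position is unknown. Conrey and Soundararajan counted the zeros in a box around the segment. We instead expand the mollified $L$-function near $s=\half$ in spherical Bessel functions. The coefficients turn out to be asymptotically orthogonal over the family. A real zero near $\half$ forces one fixed quadratic expression in these coefficients to be large, wherever the zero lies.

\begin{theorem}\label{main}
For every sufficiently large prime $p$, at least $\frac{99}{200}$ of the primitive Dirichlet characters $\chi$ {\rm (mod $p$)} satisfy
\begin{align*}
L(\sigma,\chi)\neq0\qquad\text{for all } 0<\sigma\le1.
\end{align*}
More precisely, there is an absolute constant $\delta>0$ such that, for at least this proportion, $L(s,\chi)$ has no zero with $0<\re s\le 1$ and $|\im s|\le\delta/\log p$.
\end{theorem}

The same coefficients control the order of vanishing at the central point. Let $P_j$ be the Legendre polynomial of degree $j$, and put
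\begin{align*}
C_r=1+\sum_{j=0}^{r-1}(2j+1)\int_1^2P_j(x)^2\,dx.
\end{align*}
Thus $C_1=2$, $C_2=9$, $C_3=62.5$, $C_4=567.5$, and $C_r^{1/r}\to7+4\sqrt3$.

\begin{theorem}\label{order}
Let $r\ge1$ and $\epsilon>0$. For every prime $p\ge p_0(r,\epsilon)$, the proportion of primitive characters $\chi$ {\rm (mod $p$)} for which $L(s,\chi)$ vanishes to order at least $r$ at $s=\half$ is at most $1/C_r+\epsilon$.
\end{theorem}

For instance, at least $\frac89-\epsilon$ of the family have at most a simple zero at the central point. Exponential decay of this kind was proved for families of modular $L$-functions by Heath-Brown and Michel \cite{heamic}, by another method.

The natural goal in Theorem \ref{main} is Murty's conditional proportion $\half-\epsilon$. The case $r=1$ of Theorem \ref{order} attains it at the central point. On the whole segment we fall short by just under half a percent, which is the cost of excluding the other real zeros. Going beyond $\half$ seems to need further input even at the central point; compare the optimality theorem of \v Cech and Matom\"aki \cite{cecmat}.

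We write $\LL=\log p$ and $e(x)=e^{2\pi ix}$, and $\overline m$ is the inverse of $m$ modulo $p$. In an exponent, $\epsilon$ stands for any small positive number, on which implied constants may depend.

%==================================
\section{The work of Selberg and of Michel and VanderKam}
%==================================

This section collects the classical part of the argument and isolates the sum for which a new estimate is needed.

Fix $\kappa\in\{0,1\}$. Let $\mathcal F$ be the set of primitive characters modulo $p$ with $\chi(-1)=(-1)^\kappa$, and let $\E$ denote the average over $\mathcal F$. We prove both theorems for each parity separately. Note that $\mathcal F$ is closed under complex conjugation.

Zeros far from the central point are handled by a special case of Selberg's density theorem \cite[Theorem 4]{selberg}; see \cite{hiazha} for an explicit version.

\begin{lemma}[Selberg]\label{density}
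There is an absolute constant $c>0$ such that, for $A\ge1$, the proportion of $\chi\in\mathcal F$ for which $L(s,\chi)$ has a zero with $\re s\ge\half+A/\LL$ and $|\im s|\le1/\LL$ is $O(e^{-cA})$.
\end{lemma}

Near the central point we use a mollifier whose shape varies with the point. For a real function $g\in C_c^\infty((1,2))$ and $b\in\mathbb C$, put
\begin{align*}
Q_{g,b}(v)=\int_{1+2v}^\infty g(x)e^{bx}\,dx,\qquad \widehat g(b)=Q_{g,b}(0)=\int_1^2g(x)e^{bx}\,dx,
\end{align*}
and
\begin{align*}
F_g(b,\chi)=L\Big(\half+\frac{2b}{\LL},\chi\Big)\sum_{m\ge1}\frac{\mu(m)\chi(m)}{m^{\half+2b/\LL}}\,Q_{g,b}\Big(\frac{\log m}{\LL}\Big).
\end{align*}
This is an entire function of $b$, and $\overline{F_g(b,\chi)}=F_g(\overline b,\overline\chi)$. We write $\langle g,h\rangle=\int_1^2g(x)h(x)\,dx$ and
\begin{align*}
S(a,c;p)=\sum_{x\in\F_p^\times}e\Big(\frac{ax+c\overline x}{p}\Big).
\end{align*}

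The next lemma is a shifted form of calculations in \cite{iwasar,micvan}. We include a proof, in which the diagonal is treated much as in \cite{young}.

\begin{lemma}\label{moments}
Fix $0<\eta<\frac14$ and real functions $g,h\in C_c^\infty((1,2-4\eta))$. As $p\to\infty$, uniformly for $b,b'$ in any bounded subset of $\mathbb C$, we have
\begin{align}
\label{m1} \E\,F_g(b,\chi)&=\widehat g(b)+o(1),\\
\label{m2} \E\,F_g(b,\chi)F_h(b',\overline\chi)&=\widehat g(b)\widehat h(b')+2\langle g,h\rangle\frac{\sinh(b+b')}{b+b'}+o(1),\\
\label{m3} \E\,F_g(b,\chi)F_h(b',\chi)&=\widehat g(b)\widehat h(b')+O(|\mathcal B_+|+|\mathcal B_-|)+o(1).
\end{align}
Here
\begin{align}\label{bdef}
\mathcal B_\pm=\frac1p\sum_{n,m\le p^{1-\eta/2}}x_ny_mS(\pm n,\overline m;p)
\end{align}
for certain coefficients $x_n\ll p^\epsilon n^{-\half}$ and $y_m\ll p^\epsilon m^{-\half}$.
\end{lemma}

\begin{proof}
Put $\alpha=2b/\LL$ and $\beta=2b'/\LL$. Both mollifiers are supported on $m\le p^{\half-2\eta}$.

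We have $\E\chi(k)\overline\chi(l)\ll1/p$ unless $k\equiv\pm l\bmod p$. If this congruence holds and $k>l$, then $k=jp\pm l$ with $j\ge1$ and $k\ge jp/2$. Hence, for $Z<p^2$ and any coefficients $a_{k,l}\ll p^\epsilon$,
\begin{align}\label{orth}
\E\sum_{kl\le Z}\frac{a_{k,l}\,\chi(k)\overline\chi(l)}{(kl)^\half}=\sum_{k^2\le Z}\frac{a_{k,k}}{k}+O\big(Z^\half p^{-1+\epsilon}\big).
\end{align}
By the P\'olya--Vinogradov inequality, the Dirichlet series of $L(\half+\alpha,\chi)$ may be cut at $p^{5/4}$ with an error $O(p^{-1/8+\epsilon})$. The mollifier has mean square $O(p^\epsilon)$. So \eqref{m1} follows from \eqref{orth} with $Z=p^{7/4}$.

For the second moments we use the functional equation
\begin{align*}
L(\thalf+s,\chi)=\omega_\chi\,p^{-s}G(s)L(\thalf-s,\overline\chi),\qquad G(s)=\pi^s\frac{\Gamma(\frac14+\frac{\kappa-s}2)}{\Gamma(\frac14+\frac{\kappa+s}2)},
\end{align*}
where $\omega_\chi=i^{-\kappa}p^{-\half}\tau_\chi$ and $\tau_\chi$ is the Gauss sum. Let $\Omega(z)=\int w(u)e^{zu}du$, where $w$ is smooth, even, supported in $[-\eta,\eta]$, and has integral $1$. If $D$ is entire and of polynomial growth in vertical strips, then for $Y>0$
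\begin{align}\label{afe}
D(0)=\frac1{2\pi i}\int_{(2)}\big(D(s)Y^s+D(-s)Y^{-s}\big)\Omega(s\LL)\frac{ds}s.
\end{align}
Define
\begin{align*}
V(y)=\frac1{2\pi i}\int_{(2)}y^{-s}\Omega(s\LL)\frac{ds}s,
\end{align*}
and define $V^*(y)$ likewise with the extra factor $G(\alpha-s)G(\beta-s)$. Both functions are $O_A((p^\eta/y)^A)$ for every $A>0$, and $V(y)=1$ for $y<p^{-\eta}$.

\smallskip
\emph{Proof of \eqref{m2}.} By \eqref{afe} with $Y=p$, the product $L(\half+\alpha,\chi)L(\half+\beta,\overline\chi)$ equals
\begin{align*}
\sum_{n_1,n_2}\frac{\chi(n_1)\overline\chi(n_2)}{(n_1n_2)^\half}\Big(n_1^{-\alpha}n_2^{-\beta}V\Big(\frac{n_1n_2}p\Big)+p^{-\alpha-\beta}n_1^\beta n_2^\alpha V^*\Big(\frac{n_1n_2}p\Big)\Big).
\end{align*}
Multiply by the mollifiers and apply \eqref{orth} with $Z=p^{2-2\eta}$. Up to $o(1)$, only the terms with $m_1n_1=m_2n_2$ remain. For variables with positive real parts, a comparison of Euler factors gives
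\begin{align*}
\sum_{m_1n_1=m_2n_2}\frac{\mu(m_1)\mu(m_2)}{n_1^{\half+u_1}m_1^{\half+v_1}n_2^{\half+u_2}m_2^{\half+v_2}}=\frac{\zeta(1+u_1+u_2)\zeta(1+v_1+v_2)}{\zeta(1+u_1+v_2)\zeta(1+u_2+v_1)}\,\mathcal A.
\end{align*}
The Euler product $\mathcal A$ is holomorphic and bounded when all real parts exceed $-\frac18$, and it equals $1$ at the origin.

Let $Q_1,Q_2$ be $Q_{g,b},Q_{h,b'}$ multiplied by a fixed smooth function that is $1$ on $[0,\infty)$ and $0$ on $(-\infty,-1]$. For a large constant $C$, write
\begin{align*}
Q_j(v)=\frac1{2\pi i}\int_{(C)}\widetilde Q_j(z_j)e^{-z_jv}\,dz_j.
\end{align*}
The functions $\widetilde Q_j$ decay rapidly, uniformly in $b,b'$. In $V$ and $V^*$ put $s=z/\LL$ with $\re z=C$. For $\re u\ge1$ we have $\zeta(1+u/\LL)\ll\LL$ and $1/\zeta(1+u/\LL)\ll|u|/\LL$. Also $\zeta(1+u/\LL)\sim\LL/u$ for bounded $u$. Put $c=2(b+b')$. By dominated convergence, the diagonal is $o(1)$ plus
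\begin{multline*}
\frac1{(2\pi i)^3}\iiint\frac{\widetilde Q_1(z_1)\widetilde Q_2(z_2)e^z\Omega(z)}{c+z_1+z_2}\\
\times\Big(\frac{(c+z+z_1)(c+z+z_2)}{2z+c}+e^{-c}\frac{(z+z_1)(z+z_2)}{2z-c}\Big)\frac{dz}z\,dz_1\,dz_2.
\end{multline*}
To evaluate this we may assume by continuity that $c\ne0$. Move the $z$-contour to the far left. The residues at $z=\pm c/2$ cancel. The residue at $z=0$ is
\begin{align*}
\widetilde Q_1(z_1)\widetilde Q_2(z_2)\Big(1+\frac{1-e^{-c}}c\cdot\frac{z_1z_2}{c+z_1+z_2}\Big).
\end{align*}
Since $(c+z_1+z_2)^{-1}=\int_0^\infty e^{-(c+z_1+z_2)v}dv$, the triple integral equals
\begin{align*}
Q_1(0)Q_2(0)+\frac{1-e^{-c}}c\int_0^\infty e^{-cv}Q_1'(v)Q_2'(v)\,dv.
\end{align*}
The last integral is $2e^{c/2}\langle g,h\rangle$, and \eqref{m2} follows.

\smallskip
\emph{Proof of \eqref{m3}.} By \eqref{afe} with $Y=p^{1+2\eta}$, the product $L(\half+\alpha,\chi)L(\half+\beta,\chi)$ equals
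\begin{align*}
\sum_{n_1,n_2}\frac{\chi(n_1n_2)}{n_1^{\half+\alpha}n_2^{\half+\beta}}V\Big(\frac{n_1n_2}{p^{1+2\eta}}\Big)+\frac{\omega_\chi^2}{p^{\alpha+\beta}}\sum_{n_1,n_2}\frac{\overline\chi(n_1n_2)}{n_1^{\half-\alpha}n_2^{\half-\beta}}V^*\Big(\frac{n_1n_2}{p^{1-2\eta}}\Big).
\end{align*}
The product of the two mollifiers has the form $\sum_{m\le p^{1-4\eta}}y_m\chi(m)$. By \eqref{orth} with $Z=p^{2-\eta/2}$, the first sum contributes $\widehat g(b)\widehat h(b')+o(1)$. The second may be cut at $n=n_1n_2\le p^{1-\eta/2}$. Opening the Gauss sums gives
\begin{align*}
\E\,\omega_\chi^2\chi(m)\overline\chi(n)=\frac{p-1}{2p|\mathcal F|}\big((-1)^\kappa S(n,\overline m;p)+S(-n,\overline m;p)\big)+O(p^{-2}),
\end{align*}
and \eqref{m3} follows.
\end{proof}

Plancherel's inequality gives $\mathcal B_\pm\ll p^\epsilon$, which just fails to be enough. We improve on it in the next section.

%==================================
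\section{Proof of Theorem \ref{main}}
%==================================

We begin with square root cancellation in a complete sum of products of Kloosterman sums arranged in a cycle. Indices are read modulo $k$, and $1/\infty=0$.

\begin{lemma}\label{cycle}
Let $k\ge3$. Let $s_1,\dots,s_k\in\F_p$ be distinct, and let $a_1,\dots,a_k\in\F_p^\times$. Then
\begin{align}\label{cyclesum}
\sum_{\substack{z_1,\dots,z_k\in\PP^1(\F_p)\\ z_i\ne s_{i-1},\,s_i}}\ \prod_{i=1}^kS\Big(a_i,\frac1{z_{i+1}-s_i}-\frac1{z_i-s_i};p\Big)\ll_kp^k.
\end{align}
\end{lemma}

\begin{proof}
Fix a prime $\ell\ne p$. All cohomology is taken over $\overline\F_p$. Given a sheaf on an open subset $\iota:U\to X$, its \emph{boundary stalk} at a point of $X\setminus U$ means the stalk there of its image under $R\iota_*$. Boundary stalks are compatible with smooth pullback, and with external tensor products by the K\"unneth formula \cite[\S4.2.7]{bbd}.

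\smallskip
\emph{Step 1: the Kloosterman sheaf.} For $a\neq0$, let $\K=\K_a$ be the sheaf on $\A^1$ obtained by applying $R^1\mathrm{pr}_!$ to the Artin--Schreier sheaf of $a/y+uy$, where $\mathrm{pr}:\Gm\times\A^1\to\A^1$ is $(y,u)\mapsto u$. The other $R^i\mathrm{pr}_!$ vanish, and $\K$ has trace function $-S(a,u;p)$. We use the following standard facts \cite[Sommes trig., \S7]{sga}, \cite[Chapters 4 and 7]{gkm}.

On $\Gm$, the sheaf $\K$ is lisse of rank $2$ and pure of weight $1$, with determinant $\Ql(-1)$. It is totally wild at $\infty$. Its monodromy at $0$ is a single unipotent block, and its stalk at $0$ is the line of invariants, on which Frobenius acts trivially. So on the henselization of $\A^1$ at $0$ there is an exact sequence
\begin{align}\label{filtration}
0\to\Ql\to\K\to\Ql(-1)_{\{u\ne0\}}\to0,
\end{align}
where the subscript denotes extension by zero. We record two consequences.
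\begin{itemize}
\item[(A)] For $\A^1\subset\PP^1$, the boundary stalk of $\K$ at $\infty$ is zero.
\item[(B)] For $\A^2\subset\PP^1\times\PP^1$, all boundary stalks of the pullback $\K(x'-x)$ are zero.
\end{itemize}
Statement (A) holds because $\K$ is totally wild. It implies (B) at all boundary points other than $(\infty,\infty)$, since near them $x'-x$ is a smooth map to $\PP^1$. Next, integrating over $u$ first shows that $H_c^*(\A^1,\K)=0$, and then $H^*(\A^1,\K)=0$ by (A). After a linear change of variables, we see that both $H_c^*$ and $H^*$ of $\K(x'-x)$ on $\A^2$ vanish. The long exact sequence relating them shows that the one remaining boundary stalk vanishes too.

\smallskip
\emph{Step 2: reduction to the boundary.} Let $X=(\PP^1)^k$ and $U=\prod_i(\PP^1\setminus\{s_{i-1},s_i\})$. Put
\begin{align*}
x_i=\frac1{z_i-s_i},\qquad x_i'=\frac1{z_{i+1}-s_i},\qquad u_i=x_i'-x_i,\qquad \G=\bigotimes_{i=1}^ku_i^*\K_{a_i}.
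\end{align*}
Up to sign, the sum \eqref{cyclesum} is the alternating trace of Frobenius on $H_c^*(U,\G)$. Up to a shift in degree, this is the compactly supported cohomology of the Artin--Schreier sheaf of $\sum_i(a_i/y_i+u_iy_i)$ on $U\times\Gm^k$. The total dimension of such cohomology is bounded in terms of the number of variables and the number and degrees of the defining polynomials \cite[Theorem 12]{betti}, so it is $O_k(1)$. It therefore suffices to show that every Frobenius eigenvalue on $H_c^d(U,\G)$ has modulus at most $p^k$.

The sheaf $\G$ has weights at most $k$. By Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{weil2}, the eigenvalues have modulus at most $p^{(k+d)/2}$, which settles the case $d\le k$. For $d>k$ we have $H^d(U,\G)=0$, because $U$ is affine of dimension $k$. Then $H_c^d(U,\G)$ is a quotient of $H^{d-1}(X\setminus U,R\iota_*\G)$. So it is enough to prove two claims: the boundary stalks of $\G$ vanish except at the $k$ points $(s_i,\dots,s_i)$, and at those points the eigenvalues have modulus at most $p^k$.

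\smallskip
\emph{Step 3: points off the diagonal.} Let $\xi=(\xi_1,\dots,\xi_k)$ be a geometric point of $X\setminus U$ whose coordinates are not all equal. Say that the index $i$ has
\begin{itemize}
\item type 0 if $\xi_i=\xi_{i+1}\ne s_i$;
\item type 1 if exactly one of $\xi_i,\xi_{i+1}$ equals $s_i$;
\item type 2 if $\xi_i=\xi_{i+1}=s_i$.
\end{itemize}
For any other index, $u_i$ is regular and nonzero at $\xi$, so the corresponding factor of $\G$ extends to a lisse sheaf near $\xi$ and may be ignored. Define a map $\varphi$ near $\xi$ with components $u_i\in\A^1$ for type 0, $u_i\in\PP^1$ for type 1, and $(x_i,x_i')\in\PP^1\times\PP^1$ for type 2.

We claim that $\varphi$ is smooth at $\xi$. Use the same local coordinate on $\PP^1$ for equal coordinates of $\xi$. Up to invertible linear changes, the differentials of the components at $\xi$ are as follows. Type 0 gives $dz_{i+1}-dz_i$. Type 1 gives $dz_l$, where $l\in\{i,i+1\}$ satisfies $\xi_l=s_i$. Type 2 gives both $dz_{i+1}-dz_i$ and $dz_i$. Now split the cycle of indices into maximal runs on which $\xi_l$ is constant. No run is the whole cycle, and each differential involves only one run. Those belonging to a given run are its consecutive differences and at most one $dz_l$, because the $s_i$ are distinct. They are linearly independent, which proves the claim.

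Near $\xi$, therefore, $(U,\G)$ is the smooth pullback of an external product, up to lisse factors. Since $\xi\notin U$, some index has type 1 or 2. By (A) or (B), the boundary stalk at $\xi$ vanishes.

\smallskip
\emph{Step 4: points on the diagonal.} By symmetry we may take $\xi=(s_k,\dots,s_k)$. Near $\xi$, the set $U$ is given by $z_1,z_k\ne s_k$. For $i<k$, the function $u_i$ is regular there and vanishes exactly on $z_i=z_{i+1}$. Work on the henselization of $X$ at $\xi$. To each factor with $i<k$ apply \eqref{filtration} and the exact sequence
\begin{align*}
0\to\Ql(-1)_{\{u_i\ne0\}}\to\Ql(-1)\to\Ql(-1)_{\{u_i=0\}}\to0.
\end{align*}
By the resulting long exact sequences, every eigenvalue on the boundary stalk of $\G$ occurs on the boundary stalk of one of the sheaves
\begin{align*}
u_k^*\K_{a_k}(-e)\big|_{Z_I\cap U},\qquad Z_I=\{z_i=z_{i+1}\text{ for all }i\in I\},
\end{align*}
where $I\subset\{1,\dots,k-1\}$ and $0\le e\le k-1$. If $I$ is a proper subset, then $(x_k,x_k'):Z_I\to\PP^1\times\PP^1$ is smooth, and the stalk vanishes by (B). Otherwise $Z_I$ is the diagonal, on which $u_k=0$. The sheaf is then $\Ql(-e)$ on a punctured smooth curve, and the eigenvalues are $p^e$ and $p^{e+1}$. Both are at most $p^k$.
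\end{proof}

We can now estimate the bilinear form in \eqref{bdef}.

\begin{lemma}\label{bilinear}
For every $0<\eta<1$ there is $\nu>0$ such that, for all complex $x_n,y_m$,
\begin{align*}
\sum_{n,m\le p^{1-\eta}}x_ny_mS(\pm n,\overline m;p)\ll_\eta p^{1-\nu}\Big(\sum_n|x_n|^2\Big)^\half\Big(\sum_m|y_m|^2\Big)^\half.
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $p$ is large and that $\sum|x_n|^2=1$. Put $N=p^{1-\eta}$ and $H=\lfloor p^{\eta/4}\rfloor$. Fix an even integer $k>8/\eta$, so that $H^{k/2}\ge p+1$.

We work in $\ell^2(\PP^1(\F_p))$. Define a unit vector $f$ by $f(\infty)=0$ and
\begin{align*}
f(z)=p^{-\half}\sum_{n\le N}x_ne\Big(\frac{\pm nz}p\Big)\qquad(z\in\F_p).
\end{align*}
Define a linear map $T$ into $\ell^2(\F_p^\times)$ by
\begin{align*}
(T\psi)(m)=p^{-\half}\sum_{z\in\PP^1(\F_p)\setminus\{0\}}\psi(z)e\Big(\frac{\overline m\,\overline z}p\Big),
\end{align*}
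where $\overline\infty=0$. By Plancherel, $\|T\|\le1$. The sum in the lemma is $p\sum_my_m(Tf)(m)$. So we must show that
\begin{align*}
\lambda=\sum_{m\le N}|(Tf)(m)|^2
\end{align*}
is bounded by a negative power of $p$.

Consider the Fej\'er kernel
\begin{align*}
\Phi(m)=\Big|\frac1H\sum_{a=1}^He\Big(\frac{am}p\Big)\Big|^2=\frac1H+\sum_{0<|a|<H}\gamma_ae\Big(\frac{am}p\Big).
\end{align*}
We have $\gamma_a\ge0$ and $\sum\gamma_a\le1$, and $\Phi(m)\ge\frac13$ for $0\le m\le p/(2H)$. Let $A_0=T^*(\Phi-\frac1H)T$, where the middle factor acts by multiplication. Let $A_s$ be the conjugate of $A_0$ by the translation $z\mapsto z+s$. It is self-adjoint of norm at most $1$. Its matrix entries are
\begin{align}\label{kernel}
A_s(z,z')=\frac1p\sum_{0<|a|<H}\gamma_aS\Big(a,\frac1{z'-s}-\frac1{z-s};p\Big)
\end{align}
for $z,z'\ne s$, and zero otherwise. Put $A=\frac1H\sum_{s=1}^HA_s$.

We first show that
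\begin{align}\label{trace}
\tr A^k\ll_k1.
\end{align}
By \eqref{kernel} and Lemma \ref{cycle}, we have $\tr(A_{s_1}\cdots A_{s_k})\ll_k1$ when the $s_i$ are distinct. To handle repetitions we use a device of Pisier \cite{pisier}. For a partition $\pi$ of $\{1,\dots,k\}$, let $\Sigma(\pi)$ be the sum of $\tr(A_{s_1}\cdots A_{s_k})$ over the tuples in $\{1,\dots,H\}^k$ that are constant on each block of $\pi$. By inclusion--exclusion, the sum over distinct tuples is a linear combination of the $\Sigma(\pi)$ with coefficients $O_k(1)$. The partition into singletons has coefficient $1$ and contributes $H^k\|A\|_k^k$, where $\|A\|_k=(\tr A^k)^{1/k}$ is the Schatten norm.

Any other partition has $r\le k-2$ singletons and at most $(k-r)/2$ further blocks. Sum over the singleton variables first, which puts $HA$ in $r$ positions of the product. Each remaining factor has $\|A_s\|_k\le(p+1)^{1/k}\le H^\half$. H\"older's inequality for Schatten norms gives
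\begin{align*}
|\Sigma(\pi)|\le H^{(k-r)/2}\,(H\|A\|_k)^r\,H^{(k-r)/2}=H^k\|A\|_k^r.
\end{align*}
Hence $\|A\|_k^k\ll_k1+\|A\|_k^{k-2}$, which proves \eqref{trace}.

Next we produce many vectors on which $A$ is large. For a prime $q\le H$ let $f_q(z)=f(qz)$. Then $(Tf_q)(qm)=(Tf)(m)$ and $qN\le p/(2H)$, so $\langle A_0f_q,f_q\rangle\ge\frac\lambda3-\frac1H$. Translation by $s\le H$ changes $f_q$ by at most $2\pi sqN/p\le2\pi H^{-2}$ in norm. Therefore
\begin{align}\label{lower}
\langle Af_q,f_q\rangle\ge\frac\lambda3-O\Big(\frac1H\Big).
\end{align}
An integer below $p$ has at most $2\LL$ prime factors. So for any numbers $t_q$, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{align*}
\Big\|\sum_qt_qf_q\Big\|^2=\sum_{n\le NH}\Big|\sum_{q\mid n}t_qx_{n/q}\Big|^2\le2\LL\sum_q|t_q|^2,
\end{align*}
where $x_n=0$ for $n>N$. Thus the operator $\sum_qf_qf_q^*$ has norm at most $2\LL$. Since $A^k$ is positive semidefinite, Jensen's inequality and \eqref{trace} yield
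\begin{align*}
\sum_q\langle Af_q,f_q\rangle^k\le\sum_q\langle A^kf_q,f_q\rangle\le2\LL\tr A^k\ll_k\LL.
\end{align*}
There are $\gg H/\LL$ primes $q\le H$. Comparing with \eqref{lower}, we find that $\lambda\ll_k(\LL^2/H)^{1/k}$, as required.
\end{proof}

Applying Lemma \ref{bilinear} with $\eta/2$ in place of $\eta$, we see that $\mathcal B_\pm=o(1)$ in \eqref{m3}. We now turn to the detection of zeros. Put
\begin{align*}
R_g(b)=R_g(b,\chi)=\widehat g(b)-\thalf\big(F_g(b,\chi)+F_g(b,\overline\chi)\big).
\end{align*}
This function is entire, and it equals $\widehat g(b)-\re F_g(b,\chi)$ for real $b$. The polynomials $\phi_j=\sqrt{2j+1}\,P_j$ are orthonormal for the measure $\half dx$ on $[-1,1]$. Define
\begin{align*}
c_j(b)=\half\int_{-1}^1\phi_j(x)e^{bx}\,dx,\qquad W_{j,g}=\phi_j\Big(\frac d{db}\Big)R_g(b)\Big|_{b=0}.
\end{align*}
The $W_{j,g}$ are real-valued functions of $\chi$. We have $c_j(-b)=(-1)^jc_j(b)$ and $c_0(b)=\frac{\sinh b}b$.

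\begin{lemma}\label{coefficients}
Fix real $g,h\in C_c^\infty((1,2))$ and integers $j,l,J\ge0$. As $p\to\infty$,
\begin{align}\label{wmoments}
\E\,W_{j,g}=o(1),\qquad\E\,W_{j,g}W_{l,h}=\langle g,h\rangle\mathbf 1_{j=l}+o(1).
\end{align}
Moreover, uniformly for $b$ in bounded subsets of $\mathbb C$,
\begin{align}\label{tail}
\E\,\Big|R_g(b)-\sum_{j\le J}W_{j,g}c_j(b)\Big|^2=\langle g,g\rangle\sum_{j>J}|c_j(b)|^2+o(1).
\end{align}
\end{lemma}

\begin{proof}
By Lemmas \ref{moments} and \ref{bilinear}, we have $\E R_g(b)=o(1)$ and
\begin{align*}
\E\,R_g(b)R_h(b')=\langle g,h\rangle\cdot\half\int_{-1}^1e^{bx}e^{b'x}\,dx+o(1),
\end{align*}
locally uniformly in $b,b'$. By Cauchy's formula these asymptotics may be differentiated. This gives \eqref{wmoments}, and also $\E\,W_{j,g}R_h(b')=\langle g,h\rangle c_j(b')+o(1)$. To obtain \eqref{tail}, expand the square, and use $\overline{R_g(b)}=R_g(\overline b)$ and Parseval's identity $\sum_j|c_j(b)|^2=\half\int_{-1}^1|e^{bx}|^2dx$.
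\end{proof}

The last ingredient is a numerical inequality. Put $K_2=210$ and $K_j=560\cdot3^{j-2}$ for even $j\ge4$. Then
\begin{align}\label{cost}
\sum_{\substack{j\ge2\\ j\text{ even}}}\frac1{K_j}=\frac1{210}+\frac1{4480}=\frac{67}{13440}<\frac1{200}.
\end{align}

\begin{lemma}\label{bessel}
For all real $b$ we have
\begin{align*}
\sum_{\substack{j\ge2\\ j\text{ even}}}K_jc_j(b)^2\le4c_0(b)^2\sinh^2b.
\end{align*}
\end{lemma}

\begin{proof}
Put $t=4b^2$. For $b>0$ we have $c_j(b)^2=(2j+1)\frac{\pi}{2b}I_{j+\half}(b)^2$. The series for a product of Bessel functions \cite[\S5.4]{watson} gives
\begin{align*}
c_j(b)^2=\sum_{m\ge j}d_{m,j}\frac{2t^m}{(2m+2)!},\qquad d_{m,j}=(2j+1)\prod_{i=1}^j\frac{m+1-i}{m+1+i}.
\end{align*}
Also
\begin{align*}
4c_0(b)^2\sinh^2b=\frac{\cosh4b-4\cosh2b+3}{2b^2}=\sum_{m\ge1}(4^{m+1}-4)\frac{2t^m}{(2m+2)!}.
\end{align*}
So we must show that $\sum_{m\ge1}e_mt^m/(2m+2)!\ge0$ for $t\ge0$, where
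\begin{align*}
e_m=4^{m+1}-4-\sum_{\substack{2\le j\le m\\ j\text{ even}}}K_jd_{m,j}.
\end{align*}
For $m=2,3,4,5$ we have $d_{m,2}=\frac12,1,\frac{10}7,\frac{25}{14}$. Further, $d_{4,4}=\frac1{14}$ and $d_{5,4}=\frac3{14}$. Hence
\begin{align*}
(e_1,e_2,e_3,e_4,e_5)=(12,-45,42,360,2637).
\end{align*}
The inequality $\frac{1-x}{1+x}\le e^{-2x}$ for $0\le x\le1$ gives
\begin{align*}
\frac{3^jd_{m,j}}{2j+1}\le3^je^{-j^2/(m+1)}\le e^{(m+1)(\log3)^2/4}\le1.36^{m+1}.
\end{align*}
Since $K_j\le\frac{560}93^j$, the sum in the definition of $e_m$ is at most
\begin{align*}
\tfrac{280}9(m+1)(m+2)\,1.36^{m+1}.
\end{align*}
For $m=6$ this is less than $15000<4^7-4$, and it grows by a factor less than $4$ at each later step. So $e_m>0$ for all $m\ge5$. The terms with $m\le4$ add up to
\begin{align*}
t\Big(\half-\frac t{16}+\frac{t^2}{960}+\frac{t^3}{10080}\Big).
\end{align*}
For $t\ge0$ we have $t^2\ge20t-100$ and $t^3\ge432t-3456$. The bracket is therefore at least $\frac{89}{1680}+\frac t{840}>0$.
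\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\epsilon>0$. We choose $B$, $g$, $J$ and $\delta$ in turn, all independent of $p$, and take $p$ large.

By Lemma \ref{density}, there is $B\ge1$ such that, outside a proportion $\epsilon$ of $\mathcal F$, the function $L(s,\chi)$ has no zero with $\re s\ge\half+2B/\LL$ and $|\im s|\le1/\LL$. Choose $g\in C_c^\infty((1,2))$ with $0\le g\le1$ and
\begin{align}\label{good1}
\Big|\widehat g(b)-\int_1^2e^{bx}dx\Big|\le\epsilon\qquad(|b|\le B).
\end{align}
Write $W_j=W_{j,g}$.

By Cauchy's formula, the maximum of a holomorphic function or of its derivative on a disc is controlled by the mean square of the function on a larger circle. The sum on the right of \eqref{tail} tends to $0$ locally uniformly as $J\to\infty$. So, by Markov's inequality, we may fix $J$ such that
\begin{align}\label{good2}
\Big|R_g(b)-\sum_{j\le J}W_jc_j(b)\Big|\le\epsilon\qquad(|b|\le B)
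\end{align}
outside a proportion $\epsilon$ of $\mathcal F$. In the same way, \eqref{m2} lets us fix $0<\delta<1$ such that
\begin{align}\label{good3}
\Big|\frac{\partial}{\partial b}F_g(b,\chi)\Big|\le\frac\epsilon\delta\qquad(|b|\le B+1)
\end{align}
outside a proportion $\epsilon$ of $\mathcal F$.

Let $\chi$ lie outside these three exceptional sets. Suppose that $L(s,\chi)$ has a zero $\rho$ with $0<\re\rho\le1$ and $|\im\rho|\le\delta/\LL$. Then $1-\overline\rho$ is also a zero. These two points are $\half+2(\pm b+i\tau)/\LL$, with $0\le b\le B$ and $|\tau|\le\delta/2$. By \eqref{good3}, we have $|F_g(\pm b,\chi)|\le\epsilon$, and so $|R_g(\pm b)-\widehat g(\pm b)|\le\epsilon$. Average over the two signs and use \eqref{good1} and \eqref{good2}. Since $\int_1^2\cosh(bx)\,dx=c_0(b)(2\cosh b-1)$, we get
\begin{align*}
\Big|\sum_{\substack{0\le j\le J\\ j\text{ even}}}W_jc_j(b)-c_0(b)(2\cosh b-1)\Big|\le3\epsilon.
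\end{align*}
As $c_0(b)\ge1$, there is a real number $y$ with $|2y-(1+W_0)|\le3\epsilon$ such that
\begin{align*}
\sum_{\substack{2\le j\le J\\ j\text{ even}}}W_jc_j(b)=2c_0(b)(\cosh b-y).
\end{align*}
By the Cauchy--Schwarz inequality and Lemma \ref{bessel},
\begin{align*}
(\cosh b-y)^2\le\Delta\sinh^2b,\qquad\text{where }\Delta=\sum_{\substack{2\le j\le J\\ j\text{ even}}}\frac{W_j^2}{K_j}.
\end{align*}
If $b=0$, this says that $y=1$. If $b>0$, we use the identity
\begin{align*}
(\cosh b-y)^2=(1-y^2)\sinh^2b+(y\cosh b-1)^2.
\end{align*}
In both cases $y^2+\Delta\ge1$. Therefore
\begin{align*}
\tfrac14\big(|1+W_0|+3\epsilon\big)^2+\Delta\ge1.
\end{align*}

The left side no longer involves the position of the zero, and it is nonnegative for every $\chi\in\mathcal F$. Since $\langle g,g\rangle\le1$, it follows from \eqref{wmoments} and \eqref{cost} that its mean is at most $\frac14(\sqrt2+3\epsilon)^2+\frac{67}{13440}+o(1)$. So the proportion of $\chi\in\mathcal F$ with a zero in the rectangle is at most
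\begin{align*}
\tfrac14(\sqrt2+3\epsilon)^2+\tfrac{67}{13440}+3\epsilon+o(1).
\end{align*}
For a small enough absolute constant $\epsilon$ and large $p$, this is less than $\frac{101}{200}$.
\end{proof}

%==================================
\section{Proof of Theorem \ref{order}}
%==================================

Suppose that $L(s,\chi)$ vanishes to order at least $r$ at $s=\half$. Then so does $L(s,\overline\chi)$, and $R_g(b)-\widehat g(b)$ vanishes to order at least $r$ at $b=0$, for every $g$. Hence
\begin{align*}
W_{j,g}=\phi_j\Big(\frac d{db}\Big)\widehat g(b)\Big|_{b=0}=\langle g,\phi_j\rangle\qquad(0\le j<r).
\end{align*}
Choose real functions $g_0,\dots,g_{r-1}\in C_c^\infty((1,2))$, with $g_j$ close to $\phi_j$ in $L^2(1,2)$, and put $W=1+\sum_{j<r}W_{j,g_j}$. For the characters under consideration, $W=1+\sum_{j<r}\langle g_j,\phi_j\rangle$. On the other hand, \eqref{wmoments} gives
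\begin{align*}
\E\,W^2=1+\sum_{j<r}\langle g_j,g_j\rangle+o(1).
\end{align*}
By Markov's inequality, the proportion of these characters is at most
\begin{align*}
\frac{1+\sum_{j<r}\langle g_j,g_j\rangle}{\big(1+\sum_{j<r}\langle g_j,\phi_j\rangle\big)^2}+o(1).
\end{align*}
As each $g_j$ tends to $\phi_j$, the fraction tends to $1/C_r$. This completes the proof.\qed

\end{document}
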